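\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\covol}{covol}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Almost polynomial bounds for the structure of approximate rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Krupi\'nski and Machado showed that a finite $K$-approximate subring of any ring is covered by $O_K(1)$ cosets of a subring which is nilpotent modulo a small ideal. Their proof gives no bound on the number of cosets, and they asked for a polynomial one.

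We prove that $K^{(\log\log K)^{O(1)}}$ cosets suffice, with nilpotency class at most $(1+o(1))\log_2K$. The class cannot be brought below $\lfloor\log_2K\rfloor$. In characteristic $m$ we obtain a polynomial bound: the approximate subring is $(2K)^{O(m^3)}$-commensurable with a finite subring. A quantitative sum--product theorem for all rings follows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Erd\H{o}s and Szemer\'edi \cite{ES} proved that a finite set of integers grows by a power under addition or under multiplication. Power growth was later established in prime fields \cite{BKT}, for sets with few zero divisors in any ring \cite{Tao}, and in $\Z/q\Z$ under non-concentration assumptions \cite{Bou}. Krupi\'nski and Machado \cite{KM} found a statement that holds in every ring: the only obstruction to growth is a large subring which is nilpotent modulo a small ideal. They use model-theoretic compactness, so their rate of growth is an unspecified function tending to infinity. We obtain an explicit rate.

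\begin{theorem}[Sum--product phenomenon]\label{thm:sp}
There is an absolute constant $C$ with the following property. Let $\epsilon>0$ and let $X$ be a finite subset of a ring $R$, with $|X|$ large in terms of $\epsilon$. Then:
\begin{itemize}
\item either $|X+X+X\cdot X|\ge |X|^{1+(\log\log|X|)^{-C}}$,
\item or there are a subring $S$ and an ideal $I\lhd S$ such that $S/I$ is nilpotent, $|I|\le|X|^{1+\epsilon}$ and $|(X-X)\cap S|\ge|X|^{1-\epsilon}$.
\end{itemize}
If $R$ has characteristic $m>0$ and $|X|$ is large in terms of $\epsilon$ and $m$, the first exponent may be replaced by $1+\epsilon/(Cm^3)$, and one may take $I=S$.
\end{theorem}

The underlying results concern approximate subrings, introduced in \cite{Kru}. A set $X=-X$ containing $0$ is a \emph{$K$-approximate subring} if $K$ additive translates of $X$ cover $(X+X)\cup X\cdot X$. Throughout, $K$ is a positive integer. Two sets are \emph{$N$-commensurable} if each is covered by $N$ additive translates of the other. We write $nX$ for the $n$-fold sumset and $\langle X\rangle$ for the subring generated by $X$. Put $X_0=X$ and $X_{n+1}=X_n+X_n+X_n\cdot X_n$. A ring is \emph{nilpotent of class at most $c$} if all products of $c+1$ elements vanish.

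The main theorem of \cite{KM} (Theorem 1.3 there) provides constants $N_1,\dots,N_4$, depending only on $K$, with the following property.
\begin{quote}
$(\dagger)$ For every finite $K$-approximate subring $X$ there are an $N_1$-approximate subring $Y\subseteq 4X+X\cdot4X$, which is $N_2$-commensurable with $X$, and an ideal $I\subseteq Y_{N_3}$ of $\langle Y\rangle$, such that $\langle Y\rangle/I$ is nilpotent of class at most $N_4$.
\end{quote}
They obtain $N_1=K^{510}+K^{22}$, together with either $N_3=1$ or $N_4=\lfloor4\log_2K\rfloor$. In each case the other two constants are ineffective. Problem 1.5 of \cite{KM} asks for explicit bounds, and specifically whether $N_1,N_2,N_3$ can be polynomial and $N_4$ logarithmic. The constant $N_2$ is singled out there as the main difficulty, and we know of no earlier explicit bound for it. For approximate groups, the recent preprint \cite{QAG} proves the theorem of Breuillard, Green and Tao \cite{BGT} with quasipolynomial bounds and shows that polynomial ones are impossible.

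Here are our two main results.

\begin{theorem}[Structure of finite approximate subrings]\label{thm:main}
There is an absolute constant $C$ such that the following holds with $\Delta=C\log(2K)(\log\log16K)^C$. Let $X$ be a finite $K$-approximate subring of a ring $R$, and let $t\ge1$ be an integer. Then there are a subring $S\subseteq R$ and a finite ideal $I\lhd S$ such that:
\begin{enumerate}
\item $X$ is covered by $e^{t\Delta}$ additive cosets of $S$;
\item $I$ is covered by $e^{t\Delta}$ additive translates of $X$;
\item $S/I$ is nilpotent of class at most $\log_2K+\Delta/t$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Polynomial bound in positive characteristic]\label{thm:char}
A finite $K$-approximate subring of a ring of characteristic $m>0$ is $(2K)^{O(m^3)}$-commensurable with a finite subring.
\end{theorem}

A qualitative form of Theorem \ref{thm:char} is \cite[Theorem 5.2]{Kru}. The two theorems bound all four constants at once.

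\begin{corollary}\label{cor:N}
Statement $(\dagger)$ holds with $Y\subseteq 2X$, $N_1=K^7+K^3$, $N_3=O(\log 2N_2)$, and each of the following choices, where the asymptotics in (a) and (b) are as $K\to\infty$:
\begin{enumerate}
\item[(a)] $N_2=K^{(\log\log K)^{O(1)}}$ and $N_4=(1+o(1))\log_2K$;
\item[(b)] $N_2=\exp(K^{1+o(1)})$ and $N_4=\lfloor\log_2K\rfloor$;
\item[(c)] for rings of characteristic $m>0$: $N_2=(2K)^{O(m^3)}$ and $N_4=0$.
\end{enumerate}
\end{corollary}

In general one needs $N_2>2K$ and $N_4\ge\lfloor\log_2K\rfloor$ (Examples \ref{ex:N2} and \ref{ex:N4}). So (b) gives the exact optimal class, and (c) answers the problem positively in bounded characteristic.

In arbitrary rings we fall short of a full answer. In (a), the constants $N_1,N_3,N_4$ are as requested, but the exponent of $N_2$ is a power of $\log\log K$ rather than a constant. One such factor is present in the best known Freiman--Ruzsa theorem, which we use, but our argument would lose others even under the polynomial Freiman--Ruzsa conjecture. We also do not recover the value $N_3=1$. The ideal is controlled instead by Theorem \ref{thm:main}(2) and, in (a), by a polylogarithmic $N_3$.

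Finally, we remove torsion-freeness from the Gromov-type theorem of \cite{KM}, which was left open there.

\begin{theorem}\label{thm:gromov}
Every finitely generated ring of polynomial growth, in the sense of \cite[Definition 6.5]{KM}, has a nilpotent subring of finite index.
\end{theorem}

\subsection{Overview of the methods}
Starting from an effective Freiman--Ruzsa theorem is suggested in \cite{KM}. We use those of Gowers, Green, Manners and Tao \cite{GGMT} and of Raghavan \cite{Rag}. The difficulty is to pass from additive to multiplicative structure at small cost.

Suppose that $X$ has been replaced by an additive subgroup $V$. For a single $c\in V$, the condition $cy\in V$ restricts $y$ to a subgroup of index $K^{O(1)}$. Imposing about $\log K$ such conditions already costs $\exp(O(\log^2K))$, so we need to impose far fewer.

We choose a subgroup $L\le V$ minimising $|W|/|L|^2$, where $W$ is the group generated by $L$ and $L\cdot V$. Minimality forces $W$ to be generated by $L$ and very few of the groups $Lc$. If $cy\in V$ for these few $c$, then $Wy\subseteq W$. The stabiliser of $W$ is an honest subring. A submodularity inequality removes the remaining loss (Section \ref{sec:char}).

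In general we replace subgroups by images of Euclidean balls, and orders of groups by a function defined through covolumes. This function satisfies the modular law exactly, so errors proportional to the dimension do not accumulate (Sections \ref{sec:comp} and \ref{sec:contr}). The outcome is that many elements of $2X$ act as contractions on a lattice, and hence act nilpotently (Section \ref{sec:struct}).

Several ideas come from earlier work. The minimisation is modelled on that of Petridis \cite{Pet}. Lemmas \ref{lem:comp0} and \ref{lem:comp1} are analogues of the compression of matrix spaces of low rank \cite{Fla,FR}, which also underlies the comparison of slice rank with analytic rank \cite{AKZ,CM,Lam}. Lemma \ref{lem:BL} is a discrete Brascamp--Lieb inequality, proved by the usual induction on critical subgroups (compare \cite{CDKSY}). Lemma \ref{lem:tame} is dependent random choice, and the function $h$ below comes from the slope theory of lattices \cite{Gra}. That contraction and discreteness give nilpotency is the principle behind the escape norm arguments of \cite{BGT,KM}.

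\section{Preliminaries}

Rings are associative. All implied constants are absolute.

\subsection{Additive combinatorics}
We use Ruzsa's covering lemma \cite[Lemma 2.14]{TV}: if $|A+B|\le N|B|$, then $N$ translates of $B-B$ cover $A$.

A \emph{convex coset progression of dimension $n$} in an abelian group is a set $H+\psi(\Omega\cap\Z^n)$. Here $H$ is a finite subgroup, $\Omega\subseteq\R^n$ is a symmetric convex body, and $\psi$ is a homomorphism.

\begin{fact}\label{fact:FR}
Let $X$ be a finite nonempty subset of an abelian group $G$, with $|X+X|\le K|X|$.
\begin{enumerate}
\item \cite[Theorem 1.1]{GGMT} If $G$ has exponent dividing $m$, then $X$ is covered by $(2K)^{O(m^3)}$ cosets of a subgroup of order at most $|X|$.
\item \cite[Theorem 1.4]{Rag} For some $D=O(\log(3K)\log\log(3K))$, the set $X$ is covered by $e^D$ translates of a convex coset progression of dimension at most $D$ and size at most $e^D|X|$.
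\end{enumerate}
\end{fact}

\subsection{Euclidean groups}
A \emph{Euclidean group} is a finitely generated abelian group $A$ with a Euclidean norm on $A\otimes\R$. Put $A[\rho]=\{a\in A:\|a\|\le\rho\}$. This set is finite, and $A[0]$ is the torsion subgroup.

Subgroups carry the restricted norm, quotients the quotient norm, direct sums the orthogonal norm, and tensor products the Hilbert--Schmidt norm. The norm of a homomorphism is its operator norm on the real spaces. We write $A^{(\tau)}$ for $A$ with its norm divided by $\tau$, so that $A^{(\tau)}[1]=A[\tau]$. Define
\[
\chi(A)=\log|A[0]|-\log\covol(A/A[0]),\qquad h(A)=\max_{B\le A}\chi(B).
\]
The maximum exists, since a lattice has finitely many sublattices of covolume at most $1$. A subgroup attaining it is called a \emph{maximiser}.

\begin{lemma}\label{lem:E}
Let $A$ be a Euclidean group of rank $r$.
\begin{enumerate}
\item $\chi(A)=\chi(B)+\chi(A/B)$ for $B\le A$. If $f$ is an injective homomorphism of norm at most $1$, then $\chi(A)\le\chi(f(A))$.
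\item $A[\sigma]$ is covered by $(1+2\sigma/\rho)^r$ translates of $A[\rho]$.
\item If $A[\epsilon]$ generates $A$, then $A$ has covering radius at most $r\epsilon$, and $\chi(A)\ge\log|A[0]|+r\log(1/\epsilon)$.
\item If every quotient of $A$ has $\chi\ge-\lambda$, then $A$ has covering radius at most $e^\lambda r/2$ and is generated by $A[e^\lambda r]$. This applies to any maximiser, with $\lambda=0$.
\item $h(A\oplus B)=h(A)+h(B)$, and $\bigl|h(A)-\log|A[1]|\bigr|\le r\log(2r+2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1)--(3) are elementary volume computations.

In (4), the quotients isomorphic to $\Z$ show that nonzero dual vectors have norm at least $e^{-\lambda}$. Banaszczyk's theorem \cite[Theorem 2.2]{Ban} says that the covering radius times the least norm of a nonzero dual vector is at most $r/2$. Moreover, a lattice is generated by its vectors of norm at most twice the covering radius. Quotients of a maximiser have $\chi\ge0$ by (1).

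For (5), apply (1) to $P\le A\oplus B$, its subgroup $P\cap B$, and the injection $P/(P\cap B)\to A$. This gives $h(A\oplus B)\le h(A)+h(B)$, and the reverse inequality is clear. In a maximiser of $A$, the Voronoi cells of the points of norm at most $r$ cover the ball of radius $r/2$, whose volume is at least $1$. So $|A[r]|\ge e^{h(A)}$, and (2) gives one bound. In the group generated by $A[1]$, the cells of the points of $A[1]$ lie in the ball of radius $r+1$. This gives the other bound.
\end{proof}

\subsection{Bodies}
Fix a ring $R$. A \emph{body} is a Euclidean group $A$ with an additive homomorphism $\varphi\colon A\to R$. Write $A(\rho)=\varphi(A[\rho])$ and $\ker A=\ker\varphi$. Subgroups of $A$, and quotients by subgroups of $\ker A$, are again bodies. A \emph{morphism} of bodies is a homomorphism commuting with $\varphi$. We write $A\preceq B$ if there is a morphism $A\to B$ of norm at most $1$.

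Given bodies $A,B$ and $c\in R$, we form the following bodies:
\begin{itemize}
\item $A+B$ is $A\oplus B$, with the map $\varphi(a)+\varphi(b)$;
\item $A\wedge B$ is $\{(a,b)\in A\oplus B:\varphi(a)=\varphi(b)\}$, with the map $\varphi(a)$;
\item $Ac$ is $A$, with the map $\varphi(a)c$;
\item $A\otimes B$ has the map $a\otimes b\mapsto\varphi(a)\varphi(b)$.
\end{itemize}
The \emph{size} of $A$, and the \emph{excess} of $A$ over $B$, are
\[
s(A)=h(A)-h(\ker A),\qquad \delta(A,B)=s(A+B)-s(B).
\]

\begin{lemma}\label{lem:size}
Let $A,A',B$ be bodies.
\begin{enumerate}
\item If $A\preceq B$, then $s(A)\le s(B)$. If there is a morphism $A\to B$ of norm at most $\tau$, where $\tau\ge1$, then $s(A)\le s(B)+\rk B\log\tau$.
\item $\delta(A,B)=s(A)-s(A\wedge B)=h(A)-h(A\wedge B)+h(\ker B)$.
\item With respect to $\preceq$, $\delta(A,B)$ is non-decreasing in $A$ and non-increasing in $B$. Also $\delta(A+A',B)\le\delta(A,B)+\delta(A',B)$.
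\item $s(A)=\log|A(1)|+O(r\log(r+2))$, where $r=\rk A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f\colon A\to B$ be a morphism of norm at most $1$. Take maximisers $P\le A$ and $P'\le\ker B$, and put $P_0=P\cap f^{-1}(P')\le\ker A$. Then $f$ induces a bijection $P/P_0\to(f(P)+P')/P'$ of norm at most $1$. Hence
\[
h(B)\ge\chi(f(P)+P')\ge\chi(P')+\chi(P)-\chi(P_0)\ge h(\ker B)+s(A).
\]
For the second assertion, use $A\preceq B^{(\tau)}$. Passing from $B$ to $B^{(\tau)}$ raises $h(B)$ by at most $\rk B\log\tau$ and does not lower $h(\ker B)$.

(2) As Euclidean groups, $\ker(A+B)\cong A\wedge B$ and $\ker(A\wedge B)=\ker A\oplus\ker B$. Now use the additivity of $h$.

(3) Monotonicity in $A$ follows from (1) and the definition, and monotonicity in $B$ from (1) and (2). Finally, $\delta(A+A',B)=\delta(A,A'+B)+\delta(A',B)$ and $B\preceq A'+B$.

(4) We have $|A(1)|\,|(\ker A)[1]|\le|A[2]|$ and $|A[1]|\le|A(1)|\,|(\ker A)[2]|$. Apply Lemma \ref{lem:E}(2) and (5).
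\end{proof}

A small excess gives an actual inclusion.

\begin{lemma}\label{lem:incl}
If $A[1/2]$ generates $A$ and $\delta(A,B)<\log2$, then $A(1)\subseteq B(\rk B+2)$.
\end{lemma}

\begin{proof}
Every nontrivial quotient of $A$ has $\chi\ge\log2$ by Lemma \ref{lem:E}(3). In particular $h(A)=\chi(A)$. Let $P$ be a maximiser of $A\wedge B$, let $\pi\colon P\to A$ be the projection, and let $P_0=\ker\pi\le\ker B$. By Lemma \ref{lem:size}(2),
\[
\delta(A,B)=\chi(A/\pi(P))+\bigl(\chi(\pi(P))-\chi(P/P_0)\bigr)+\bigl(h(\ker B)-\chi(P_0)\bigr).
\]
The three terms are non-negative, so each is less than $\log2$.

The first term shows that $\pi$ is onto. By the second, the bijection $P/P_0\to A$, which has norm at most $1$, has determinant at least $1/2$. So its inverse has norm at most $2$. By the third, all quotients of $P_0$ have $\chi\ge-\log2$, so $P_0$ has covering radius at most $\rk B$. Thus every $a\in A[1]$ has a preimage $(a,b)\in P$ of norm at most $2+\rk B$.
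\end{proof}

A body is \emph{$\theta$-proper} if its kernel has no nonzero element of norm at most $\theta$.

\begin{lemma}\label{lem:proper}
Every body $A$ has a $\theta$-proper quotient $\bar A$ such that $\bar A(\rho)\subseteq A(\rho+\theta\rk A)$ for all $\rho\ge0$. Every endomorphism of $A$ of norm at most $1$ which preserves $\ker A$ descends to $\bar A$.
\end{lemma}

\begin{proof}
Factor out the subgroup generated by $(\ker A)[\theta]$, and repeat. This terminates because $A$ is finitely generated. The endomorphisms in question descend at every stage.

The process is a succession of quotients by single elements of norm at most $\theta$. Factoring out a torsion element changes no norm. Factoring out any other element lowers the rank, and each element of the quotient then has a lift whose norm is larger by at most $\theta/2$.
\end{proof}

We call $\bar A$ \emph{the} $\theta$-proper quotient of $A$. Note that $A\preceq\bar A$.

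\begin{lemma}\label{lem:lift}
Let $B$ be a $3\sigma$-proper body and let $r\ge1$. Let $A$ and $V$ be bodies of rank at most $r$, generated by their elements of norm at most $1/(8r)$.
\begin{enumerate}
\item If $A(1)\subseteq B(\sigma)$, there is a morphism $f\colon A\to B$ of norm at most $4\sigma$ with $f(A[1/2])\subseteq B[\sigma]$.
\item If $A(1)\cdot V(1)\subseteq B(\sigma)$, there is a morphism $A\otimes V\to B$ of norm at most $16\sigma r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an element \emph{short} if its norm is at most $1/(8r)$.

(1) For $a\in A[1]$, let $g(a)$ be the unique element of $B[\sigma]$ with $\varphi(g(a))=\varphi(a)$. By properness, $g(a+a')=g(a)+g(a')$ whenever $a,a',a+a'\in A[1]$.

Write $a\in A[1/2]$ as a sum of short elements $x_1,\dots,x_n$. The Steinitz lemma \cite{GS} says that vectors of norm at most $\epsilon$ in $\R^r$ with sum zero can be ordered so that all partial sums have norm at most $r\epsilon$. Applied to the vectors $x_i-a/n$, it orders the $x_i$ so that all partial sums lie in $A[1]$. Hence $\sum g(x_i)=g(a)$.

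The case $a=0$ shows that $f(\sum x_i)=\sum g(x_i)$ is a well-defined morphism, and $f=g$ on $A[1/2]$. The covering radius of $A$ is at most $1/8$, so the convex hull of $A[1/2]$ contains the ball of radius $1/4$. This bounds the norm of $f$.

(2) For $a\in A[1]$ and $v\in V[1]$, let $g(a,v)\in B[\sigma]$ be the lift of $\varphi(a)\varphi(v)$. For short $a_i,v_j$, put $\beta(\sum a_i,\sum v_j)=\sum_{i,j}g(a_i,v_j)$. By (1), applied in each variable with the other fixed, $\beta$ is well defined and bilinear, and $\beta=g$ on $A[1/2]\times V[1/2]$. So $\|\beta(a,v)\|\le16\sigma\|a\|\|v\|$ on the real spaces. The singular value decomposition gives the stated bound on $A\otimes V$.
\end{proof}

\subsection{Bodies of good multipliers}
A body commensurable with $X$ may contain elements that multiply $X$ badly. The next lemma discards them.

\begin{lemma}\label{lem:tame}
Let $X$ be a finite $K$-approximate subring, let $U$ be a body, and let $E\ge\max(\rk U,\log2K)$. Suppose that $X$ and $U(1)$ are $e^E$-commensurable. Then there is a body $V_0\preceq U$ of rank at most $3\rk U$, with $|V_0(1)|\ge e^{-O(E)}|X|$, such that for every $c\in V_0(1)$ both $Xc$ and $cX$ are covered by $e^{O(E)}$ translates of $X$.
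\end{lemma}

\begin{proof}
For $x,x'\in X$, consider the body
\[
V_{x,x'}=\{(u,w,w')\in U\oplus U\oplus U:\ x\varphi(u)=\varphi(w),\ \varphi(u)x'=\varphi(w')\}
\]
with the map $\varphi(u)$. The sets $X$ and $X\cdot X$ are covered by $e^{O(E)}$ translates of $U(1/4)$. Sort the elements $c\in X$ according to the translates containing $c$, $xc$ and $cx'$. Differences within one class lie in $V_{x,x'}(1)$. So $|V_{x,x'}(1)|\ge e^{-C_1E}|X|$, with $C_1$ absolute.

Now choose $x,x'\in X$ uniformly and independently. Call $c\in U(2)$ \emph{bad} if the probability that $xc,cx'\in U(2)$ is less than $e^{-C_2E}$. The expected number of bad elements of $V_{x,x'}(2)$ is at most $e^{-C_2E}|U(2)|$. For a large absolute $C_2$, this is less than $\frac12e^{-C_1E}|X|$. Fix $x,x'$ for which the number is this small, and put $V_0=V_{x,x'}$.

For each $c\in V_0(1)$ there is then $c'\in V_0(1)$ such that neither $c'$ nor $c+c'$ is bad. So it suffices to prove the covering property for elements $c$ that are not bad. For such $c$, the set $A=\{x\in X:xc\in U(2)\}$ has at least $e^{-C_2E}|X|$ elements. By Ruzsa's lemma, $X\subseteq F+A-A$ with $|F|\le e^{O(E)}$. Hence $Xc\subseteq Fc+U(4)$. The same argument applies to $cX$.
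\end{proof}

\section{Rings of positive characteristic}\label{sec:char}

In this section, subgroups are finite additive subgroups of the ring. Averages over a subgroup are uniform.

\begin{lemma}\label{lem:comp0}
Let $L,Q,V$ be subgroups, and put $\rho=\E_{c\in V}\log[Q+Lc:Q]$. There are subgroups $L'\le L$ and $Q'\ge Q$ with $L'\cdot V\subseteq Q'$ and $\log[L:L']=\log[Q':Q]\le2\rho$.
\end{lemma}

\begin{proof}
We use induction on $|L|$. The case $\rho=0$ is trivial, so let $\rho>0$. For $a\in V$ put
\[
L_a=\{l\in L:la\in Q\},\qquad Q_a=Q+La,\qquad e(a)=\log[L:L_a]=\log[Q_a:Q].
\]
Let $\rho_a=\E_b\log[Q_a+L_ab:Q_a]$. The group $Q+L(a+b)$ contains $Q+L_ba+L_ab$, and $Q+L_ba\le Q_a$. Hence
\[
[Q+L(a+b):Q]\ge[Q_a+L_ab:Q_a]\,[Q_b+L_ba:Q_b].
\]
Averaging over $a$ and $b$ gives $\rho\ge2\E_a\rho_a$. So the mean of $e(a)+2\rho_a$ is at most $2\rho$. This quantity equals $2\rho$ whenever $e(a)=0$. Therefore some $a$ has $e(a)>0$ and $e(a)+2\rho_a\le2\rho$. Apply the induction hypothesis to $L_a$ and $Q_a$.
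\end{proof}

\begin{lemma}\label{lem:BL}
Let $W$ be a finite abelian group, and let $A$ be a random subgroup such that $\log[W:Q]\le\lambda\,\E\log[Q+A:Q]$ for all $Q\le W$. Let $g$ be a non-negative function on the subgroups of $W$, with $g(0)=0$ and
\[
g(P+P')+g(P\cap P')\le g(P)+g(P').
\]
Then $g(W)\le\lambda\,\E g(A)$.
\end{lemma}

\begin{proof}
We use induction on $|W|$, the trivial group being clear. Let $Q\ne0$ minimise $\mu=g(Q)/\log|Q|$. The function $g'(P)=g(P)-\mu\log|P|$ satisfies the same assumptions, and $g'(Q)=0$. Hence $g'(A)\ge g'(A+Q)$. The induction hypothesis in $W/Q$ gives $g'(W)\le\lambda\,\E g'(A)$. Add the inequality $\mu\log|W|\le\lambda\mu\,\E\log|A|$.
\end{proof}

\begin{theorem}\label{thm:subgroup}
Let $X$ be a finite $K$-approximate subring of any ring, and let $E\ge\log2K$. If $X$ is $e^E$-commensurable with a finite additive subgroup, then $X$ is $e^{O(E)}$-commensurable with a finite subring.
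\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:tame} to the subgroup, viewed as a body of rank $0$. We obtain a subgroup $V$ and a number $E'=O(E)$ such that $V$ is $e^{E'}$-commensurable with $X$ and
\[
[V+Vc:V]\le e^{E'},\qquad[V+cV:V]\le e^{E'}\qquad(c\in V).
\]
For $L\le V$, let $W(L)$ be the subgroup generated by $L\cup L\cdot V$. Choose $L$ minimising $\log|W(L)|-2\log|L|$, and write $W=W(L)$. Lemma \ref{lem:comp0}, applied to $V,V,V$, shows that the minimum is at most $6E'-\log|V|$. Since $|L|\le|W|$ and $|L|\le|V|$, we get
\[
[V:L]\le e^{6E'},\qquad|W|\le e^{6E'}|V|.
\]

Let $Q\le W$. Apply Lemma \ref{lem:comp0} to $L,Q+L,V$, obtaining $\rho$, $L'$ and $Q'$. Then $W(L')\le Q'$. By minimality,
\[
\log|W|\le\log|W(L')|+4\rho\le\log|Q+L|+6\rho.
\]
Consequently $\log[W:Q]\le6\,\E_c\log[Q+L+Lc:Q]$. So the random subgroup $L+Lc$ satisfies the assumption of Lemma \ref{lem:BL} with $\lambda=6$.

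For $P\le W$, put $Y_P=\{y\in V:Py\subseteq W\}$ and $g(P)=\log[V:Y_P]$. We have $Y_{P+P'}=Y_P\cap Y_{P'}$ and $Y_{P\cap P'}\supseteq Y_P+Y_{P'}$, so Lemma \ref{lem:BL} applies to $g$. If $y\in V$ and $cy\in V$, then $(L+Lc)y\subseteq W$. Thus $g(L+Lc)\le E'$ for all $c\in V$, and the lemma gives $g(W)\le6E'$.

The set $S=\{y\in W:Wy\subseteq W\}$ is a subring of order at most $e^{6E'}|V|$. It contains $L\cap Y_W$, which has index at most $e^{12E'}$ in $V$. So $S$ is $e^{O(E)}$-commensurable with $V$, and hence with $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $H$ be the subgroup given by Fact \ref{fact:FR}(1). Then $|H+X|\le(2K)^{O(m^3)}|X|$. By Ruzsa's lemma, $H$ is $(2K)^{O(m^3)}$-commensurable with $X$. Apply Theorem \ref{thm:subgroup}.
\end{proof}

\section{Compression of bodies}\label{sec:comp}

We now extend Lemma \ref{lem:comp0} to bodies. Let $r$ be an integer exceeding a large absolute constant, and put
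\[
k=\lceil2\log_2r\rceil,\qquad T=r^{20}.
\]
For a finite nonempty set $P\subseteq R$ and a symmetric set $Z\ni0$, let $p(P,Z)$ be the logarithm of the largest size of a \emph{$Z$-separated} subset of $P$, that is, one in which no two distinct elements differ by an element of $Z$.

\begin{lemma}\label{lem:comp1}
Let $L,Q,V$ be bodies with $\rk V\le r$. Suppose that $p(L(1)c,Q(1))\le2^k/6$ for all $c\in V(1)$. Then there are $a_1,\dots,a_k\in V(1)$ such that, whenever $x\in L(2^{-k})$ and $xa_j\in Q(2^{-k})$ for all $j$, we have
\[
x\cdot V(r^{-4})\subseteq(Q+La_1+\dots+La_k)(6k+2).
\]
\end{lemma}

\begin{proof}
Put $\epsilon=2^{-k-1}/(20r)\ge r^{-4}$. Since $|V[2^{-k}]|\le5^r|V[2^{-k-1}]|$, there is $\rho\le2^{-k}$ with $|V[\rho+\epsilon]|\le\frac54|V[\rho]|$. Let $\mu_j$ be the law of the image in $R$ of a sum of $2^{k-j}$ independent uniform elements of $V[\rho]$. It is supported on $V(1)$, and $\mu_j=\mu_{j+1}*\mu_{j+1}$.

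Once $a_1,\dots,a_j$ have been chosen, put
\begin{gather*}
Q_j=Q+La_1+\dots+La_j,\qquad P_j=\{x\in L(2^{-j}):xa_i\in Q(2^{-j})\text{ for all }i\le j\},\\
e_j(c)=p(P_jc,Q_j(3j+1)).
\end{gather*}
Write $Q^a,P^a,e^a$ for the objects $Q_{j+1},P_{j+1},e_{j+1}$ that result from the choice $a_{j+1}=a$. We claim that
\begin{equation}\label{eq:half}
e_j(a+b)\ge e^a(b)+e^b(a).
\end{equation}

Let $x$ range over a subset of $P^a$ whose products $xb$ form a separated set witnessing $e^a(b)$. Similarly, let $y$ range over a subset of $P^b$ witnessing $e^b(a)$. Then $x+y\in P_j$. Suppose that two of the elements $(x+y)(a+b)$ differ by an element of $Q_j(3j+1)$. Let $\xi$ and $\zeta$ be the differences of the corresponding $x$'s and $y$'s. Then $\xi,\zeta\in L(1)$ and $\xi a,\zeta b\in Q(1)$. So $\xi b+\zeta a\in Q_j(3j+3)$. It follows that $\xi b\in Q^a(3j+4)$ and $\zeta a\in Q^b(3j+4)$, which forces $\xi=\zeta=0$. This proves \eqref{eq:half}.

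Averaging \eqref{eq:half} over independent $a,b\sim\mu_{j+1}$, we can choose $a_{j+1}$ so that $\E_{\mu_{j+1}}e_{j+1}\le\frac12\E_{\mu_j}e_j$. After $k$ steps, $\E_{\mu_k}e_k\le1/6$. The nonzero values of $e_k$ are at least $\log2$, and $0\in P_k$. So the set $G$ of those $u\in V[\rho]$ with $P_k\varphi(u)\subseteq Q_k(3k+1)$ has at least $\frac34|V[\rho]|$ elements.

For $v\in V[\epsilon]$, the sets $G$ and $G+v$ both lie in $V[\rho+\epsilon]$, so they meet. Hence $P_k\varphi(v)\subseteq Q_k(6k+2)$.
\end{proof}

The bounds in the next statement have no error term depending on the rank. This is what will allow us to iterate it.

\begin{proposition}\label{prop:comp}
Let $L,Q,V$ be bodies of rank at most $r$. Suppose that $Q$ is $r$-proper, that $V[1/T]$ generates $V$, and that $\delta(Lc,Q)\le r$ for all $c\in V(1)$. Then there are $a_1,\dots,a_k\in V(1)$, a body $L'\preceq L$, and a quotient $Q''$ of $Q'=Q+La_1+\dots+La_k$ such that:
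\begin{enumerate}
\item $s(L')\ge s(L)-\kappa$ and $\rk L'\le\rk L+\kappa$, where $\kappa=k(s(Q')-s(Q))$;
\item there is a morphism $L'\otimes V\to Q''$ of norm at most $T$;
\item $Q''(\rho)\subseteq Q'(\rho+T)$ for all $\rho\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r_1=(k+1)r$, $\rho_1=8r_1^2$ and $\tau=2^k\rho_1$. For $c\in V(1)$, Lemmas \ref{lem:E}(2) and \ref{lem:size}(4) give
\[
p(L(\tau)c,Q(\tau))\le\log\frac{|(Lc+Q)(2\tau)|}{|Q(\tau/2)|}\le\delta(Lc,Q)+O(r\log r)\le\frac{2^k}{6}.
\]
So Lemma \ref{lem:comp1} applies to $L^{(\tau)},Q^{(\tau)},V$ and yields $a_1,\dots,a_k$. For $0\le j\le k$ define
\[
Z_j=\{(l,q_1,\dots,q_j)\in L\oplus Q^{\oplus j}:\varphi(l)a_i=\varphi(q_i)\text{ for all }i\le j\},
\]
with the map $\varphi(l)$. Then $Z_j\preceq L$. Let $L'$ be a maximiser of $Z_k$.

(1) The group $(\ker Q)^{\oplus k}$ has rank at most $kr$, and its nonzero elements have norm greater than $r$. By packing balls, each of its subgroups of rank $i$ has covolume at least $(r/\sqrt i)^i\ge e^i$. So each subgroup has $\chi\le-\rk$. In particular, $h(\ker Q)=0$.

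As a Euclidean group, $Z_j$ is $Z_{j-1}a_j\wedge Q$. By Lemma \ref{lem:size},
\[
h(Z_{j-1})-h(Z_j)=\delta(Z_{j-1}a_j,Q)\le\delta(La_j,Q)\le s(Q')-s(Q).
\]
Hence $\chi(L')=h(Z_k)\ge h(L)-\kappa$. Also $\ker L'\le\ker L\oplus(\ker Q)^{\oplus k}$, so $h(\ker L')\le h(\ker L)$. This gives $s(L')\ge s(L)-\kappa$.

The kernel $P_0$ of the projection $L'\to L$ lies in $(\ker Q)^{\oplus k}$. Therefore
\[
h(L)-\kappa\le\chi(L')=\chi(P_0)+\chi(L'/P_0)\le-\rk P_0+h(L).
\]
So $\rk P_0\le\kappa$, which bounds $\rk L'$.

(2) and (3). Every $x\in L'(\rho_1)$ satisfies $x\in L(\rho_1)$ and $xa_j\in Q(\rho_1)$ for all $j$. By the choice of the $a_j$,
\[
L'(\rho_1)\cdot V(r^{-4})\subseteq Q'(\sigma),\qquad\text{where }\sigma=(6k+2)\tau\le r^7.
\]
Let $Q''$ be the $3\sigma$-proper quotient of $Q'$. Then (3) holds by Lemma \ref{lem:proper}.

The body $L'$ has rank at most $r_1$ and is generated by $L'[r_1]$, by Lemma \ref{lem:E}(4). Thus $L'^{(\rho_1)}$ and $V^{(r^{-4})}$ are generated by elements of norm at most $1/(8r_1)$. Lemma \ref{lem:lift}(2) gives a morphism $L'\otimes V\to Q''$ of norm at most $16\sigma r_1r^4/\rho_1\le T$.
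\end{proof}

\section{Making multiplication contract}\label{sec:contr}

Adjoining a unit if necessary, we assume in this section that $1\in R$.

\begin{proposition}\label{prop:contr}
Let $X$ be a finite $K$-approximate subring, and let $D\ge\log K$ be an integer exceeding a large absolute constant. Suppose that $X$ is covered by $e^D$ translates of a convex coset progression of dimension at most $D$ and size at most $e^D|X|$. Then, for some $\Delta=D(\log D)^{O(1)}$, there are a body $B$ of rank at most $\Delta$ and a set $Y\subseteq B(1)\cap2X$ such that:
\begin{enumerate}
\item $B(1)$ is $e^\Delta$-commensurable with $X$, and $e^\Delta$ translates of $Y$ cover $X$;
\item for each $y\in Y$ there is an endomorphism $f_y$ of $B$, of norm at most $1/4$, with $\varphi(f_yb)=\varphi(b)y$ for all $b\in B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r=D^3$ and $\eta=1/r$, and let $k,T$ be as in Section \ref{sec:comp}. Below, $\Delta$ denotes a quantity of the form $D(\log D)^{O(1)}$ which may increase from one occurrence to the next. \emph{Few} means at most $e^\Delta$, and a set is \emph{small} if few translates of $X$ cover it.

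A sum of $(\log D)^{O(1)}$ small sets is small. If a body $A$ has rank at most $\Delta$ and $|\log\rho|\le(\log D)^{O(1)}$, then $A(\rho)$ and $A(1)$ are $e^\Delta$-commensurable. We use these two facts freely.

\medskip\noindent\emph{Step 1: the bodies $U$ and $V$.}
Let $H+\psi(\Omega\cap\Z^n)$ be the progression. Give $H\oplus\Z^n$ the norm whose unit ball is the John ellipsoid of $\Omega$. This is a body $A$ such that the progression lies between $A(1)$ and $A(\sqrt D)$. So few translates of $A(1)$ cover $X$, and $|A(1)+X|\le e^\Delta|X|$. By Ruzsa's lemma, $A(1)$ is small. Let $U$ be the $r$-proper quotient of $A$. Then $U(1)$ is $e^\Delta$-commensurable with $X$.

Take $V_0$ from Lemma \ref{lem:tame}. Let $V$ be the direct sum of the subgroup generated by $V_0[1/T]$ and a copy of $\Z$ whose generator has norm $1/T$ and maps to $1\in R$. Then $\rk V\le3D+1$, the set $V[1/T]$ generates $V$, and $1\in V(1)$. Moreover:
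\begin{enumerate}
\item[(V1)] $Xc$ and $cX$ are small for all $c\in V(1)$;
\item[(V2)] few translates of $V(\epsilon)$ cover $X$, if $\epsilon\le1/T$ and $\log(1/\epsilon)\le(\log D)^{O(1)}$.
\end{enumerate}
For (V1), write $c=c_0+j\cdot1$ with $c_0\in V_0(1)$ and $|j|\le T$. The set $\{jx:x\in X\}$ is covered by few translates of $U(T)$, so it is small. For (V2), apply Ruzsa's lemma to $V_0(\epsilon/2)$, which is small and has at least $e^{-\Delta}|X|$ elements.

\medskip\noindent\emph{Step 2: an extremal body.}
For a body $L\preceq U$, put
\[
W(L)=(L\otimes V)^{(T)},\qquad F(L)=s(W(L))-2s(L)+2\rk L.
\]
Since $1\in V(1)$, we have $L\preceq W(L)$. Thus $s(L)\le s(W(L))$ and $s(L)\le s(U)$, and $F$ is bounded below.

By (V1) and Lemma \ref{lem:size}(4), $\delta(Uc,U)\le\Delta\le r$ for $c\in V(1)$. Apply Proposition \ref{prop:comp} with $L=Q=U$. Lemma \ref{lem:size}(3) gives $s(Q')\le s(U)+\Delta$, so $\kappa\le\Delta$. Also $W(L')\preceq Q''^{(T^2)}$, and this last body has size at most $s(Q')+\Delta$, by Proposition \ref{prop:comp}(3) and Lemma \ref{lem:size}(4). Hence $\inf F\le\Delta-s(U)$.

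Fix $L\preceq U$ with $F(L)\le\inf F+\eta$. Replacing $L$ by a maximiser does not increase $F$, so we may assume that $L[\rk L]$ generates $L$. Write $W=W(L)$. From $F(L)\le\Delta-s(U)$ we obtain
\[
\rk L\le\Delta,\qquad s(L)\ge s(U)-\Delta,\qquad s(W)\le s(U)+\Delta.
\]
In particular $\rk W\le r$, and $W[1/2]$ generates $W$. By Ruzsa's lemma, few translates of $L(1/2)$ cover $X$.

Let $a_1,\dots,a_j\in V(1)$ with $j\le k$. Each $La_i$ has a morphism to $W$ of norm at most $1/T$. So there is a morphism $W+La_1+\dots+La_j\to W$ of norm at most $1+k/T^2$. By Lemma \ref{lem:size}(1), every body $Q$ of rank at most $r$ satisfies
\begin{equation}\label{eq:absorb}
s(W+La_1+\dots+La_j+Q)\le s(W+Q)+\eta.
\end{equation}

\medskip\noindent\emph{Step 3: generating $W$ from few multiples of $L$.}
Write $q(Q)=\delta(W,Q)$. We build a sequence of $r$-proper bodies along which $q$ decays geometrically. The first is the $r$-proper quotient of $L$. By \eqref{eq:absorb}, its value of $q$ is at most $s(W+L)-s(L)\le\Delta$.

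Let $Q$ be the current body, with $\rk Q\le\Delta$ and $q(Q)\le\Delta$. By \eqref{eq:absorb}, $\delta(Lc,Q)\le q(Q)+\eta\le r$ for $c\in V(1)$. So Proposition \ref{prop:comp} supplies $a_j$, $Q'$, $Q''$, $L'$ and $\kappa$. By \eqref{eq:absorb} again,
\begin{equation}\label{eq:kappa}
\kappa=k\bigl(s(Q')-s(Q)\bigr)\le k\bigl(q(Q)-q(Q')+\eta\bigr).
\end{equation}

Put $\tilde Q=Q''^{(T^3)}$. We have $W(L')\preceq W$, and there is a morphism $W(L')\to\tilde Q$ of norm at most $1/T$. Together these give a morphism $W(L')\to W\wedge\tilde Q$ of norm at most $1+T^{-2}$. Therefore
\begin{equation}\label{eq:gain}
q(\tilde Q)=s(W)-s(W\wedge\tilde Q)\le s(W)-s(W(L'))+\eta\le4\kappa+2\eta.
\end{equation}
The last inequality follows from $F(L')\ge F(L)-\eta$ and Proposition \ref{prop:comp}(1).

The next body $Q^+$ is the $r$-proper quotient of $\tilde Q$. Since $Q'\preceq\tilde Q\preceq Q^+$, we have $q(Q^+)\le q(\tilde Q)$ and $q(Q^+)\le q(Q')$. With \eqref{eq:kappa} and \eqref{eq:gain}, this gives
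\[
q(Q^+)\le\frac{4k}{4k+1}\,q(Q)+2\eta.
\]
We also have $Q\preceq Q^+$ and $\rk Q^+\le\rk Q+k\rk L$. For $\rho\ge1$, Lemma \ref{lem:proper} and Proposition \ref{prop:comp}(3) give
\[
Q^+(\rho)\subseteq Q'(T^5\rho)\subseteq Q(T^5\rho)+\sum_jL(T^5\rho)a_j.
\]

After $O(k\log r)$ rounds we reach a body $Q$ with $q(Q)<\log2$. The assumed bounds on the rank and on $q$ hold during all these rounds. We have $L\preceq Q$, and Lemma \ref{lem:incl} gives
\begin{equation}\label{eq:WQ}
W(1)\subseteq Q(r+2).
\end{equation}
Moreover, there are $c_1,\dots,c_M\in V(1)$ and $\Theta\ge T$, with $M$ and $\log\Theta$ at most $(\log D)^{O(1)}$, such that
\begin{equation}\label{eq:gen}
Q(\rho)\subseteq L(\Theta\rho)c_1+\dots+L(\Theta\rho)c_M\qquad(\rho\ge1).
\end{equation}
By (V1) and \eqref{eq:gen}, the set $Q(1)$ is small.

\medskip\noindent\emph{Step 4: contraction.}
Put $\rho=24r(r+2)$ and $\epsilon=1/(M\Theta\rho)$, and define
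\[
Y=\{y\in2X\cap L(1):c_iy\in V(\epsilon)\text{ for all }i\le M\}.
\]
By (V1) and (V2), each $c_iX$ is covered by few translates of $V(\epsilon/2)$. Also $X$ is covered by few translates of $L(1/2)$. As $M\le(\log D)^{O(1)}$, the set $X$ splits into few classes within each of which all differences lie in $Y$. So few translates of $Y$ cover $X$.

For $y\in Y$, the inclusions \eqref{eq:gen} and \eqref{eq:WQ} give
\[
Q(\rho)y\subseteq\sum_{i=1}^ML(\Theta\rho)\cdot V(\epsilon)\subseteq W(1)\subseteq Q(r+2).
\]
Let $B_0$ be the subgroup of $Q^{(r+2)}$ generated by its unit ball, and let $B$ be the $3$-proper quotient of $B_0$. Then $B[1]$ generates $B$, the set $B(1)$ is small, and $Y\subseteq L(1)\subseteq B(1)$. This proves (1). Finally,
\[
B(21r)y\subseteq B_0(24r)y\subseteq B_0(1)\subseteq B(1).
\]
Apply Lemma \ref{lem:lift}(1) to the bodies $B^{(21r)}y$ and $B$, with $\sigma=1$. It gives $f_y$, of norm at most $4/(21r)$.
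\end{proof}

\section{Structure of finite approximate subrings}\label{sec:struct}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Fact \ref{fact:FR}(2), Proposition \ref{prop:contr} applies with $D=O(\log(2K)\log\log16K)$. Let $B$, $Y$ and $f_y$ be as given there, and write $\Delta_0$ for its parameter. Put $n=\lceil\Delta_0\rceil$, $\epsilon=2^{-t}/n$ and $\theta=2^{t+1}+4$.

Let $S$ be the subring generated by $Y'=(Y-Y)\cap B(\epsilon)$. Since $Y'\subseteq4X$, it lies in the original ring. The set $Y\subseteq B(1)$ is covered by $(1+4/\epsilon)^n$ translates of $B(\epsilon/2)$, hence by as many translates of $Y'$. So $X$ is covered by $\exp(O(tn\log n))$ cosets of $S$.

Taking differences, we obtain for each $y\in Y'$ an endomorphism $f_y$ of $B$, of norm at most $1/2$, with $\varphi(f_yb)=\varphi(b)y$. These maps preserve $\ker B$, so they descend to the $\theta$-proper quotient $\bar B$. They also preserve the subgroup $\Lambda\le\bar B$ generated by the image of $B[\epsilon]$. Let $c=\rk\Lambda$.

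\medskip\noindent\emph{Nilpotency.}
The $f_y$ are contractions of the lattice $\Lambda/\Lambda[0]$, so all sufficiently long products of them vanish on it. Consider the subspaces of $\Lambda\otimes\R$ spanned by the images of all $j$-fold products. They decrease strictly with $j$ until they reach $0$. Hence all $c$-fold products vanish on $\Lambda/\Lambda[0]$.

For $y_1,\dots,y_j\in Y'$, choose $b\in\Lambda$ with $\varphi(b)=y_1$. Then $y_1\cdots y_j=\varphi(f_{y_j}\cdots f_{y_2}b)$. So the ideal $I$ of $S$ spanned by all products of $c+1$ elements lies in $\bar B(0)\subseteq B(n\theta)$. It is therefore finite and covered by $\exp(O(tn\log n))$ translates of $X$. The ring $S/I$ is nilpotent of class at most $c$.

\medskip\noindent\emph{The class.}
Write $j\star Z=\{jz:z\in Z\}$. Let $P$ be the image of $B[1]$ in $\bar B$. Choose $u_1,\dots,u_c$ in the image of $B[\epsilon]$ that freely generate a subgroup $\Gamma\cong\Z^c$. The box $P_0=\{\sum a_iu_i:0\le a_i<2^t\}$ lies in $P$, and it is a set of representatives for $\Gamma$ modulo $2^t\star\Gamma$.

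Suppose that $P$ meets exactly $\nu$ cosets of $\Gamma$. One of them contains a subset $P_1\subseteq P$ with $|P_1|\ge|P|/\nu$. The set $2^t\star P_1+P_0$ lies in a single coset and has $2^{tc}|P_1|$ elements. Adding one element of $P$ from each of the $\nu$ cosets, we get
\[
|P+P+2^t\star P|\ge2^{tc}|P|.
\]
The set on the left lies in $\bar B[2^t+2]$, on which $\varphi$ is injective. Hence
\[
|B(1)+B(1)+2^t\star B(1)|\ge2^{tc}|B(1)|.
\]

On the other hand, $K$ translates of $X$ cover $2\star X$. By induction, $K^t$ translates of $X$ cover $2^t\star X$. Since $B(1)$ and $X$ are $e^{\Delta_0}$-commensurable, it follows that $2^{tc}\le e^{4\Delta_0}K^{t+2}$. Thus $c\le\log_2K+O(n)/t$. The theorem holds with $\Delta=O(n\log n)$, which has the required form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:N}]
Let $S$ be a subring and $I$ a finite ideal of $S$ such that $S/I$ is nilpotent of class at most $c$. Suppose that $N$ cosets of $S$ cover $X$ and that $N$ translates of $X$ cover $I$. Put $Y=2X\cap S$.

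A translate of $X$ meets any additive subgroup $G$ within a translate of $2X\cap G$. The sets $Y+Y\subseteq4X$ and $Y\cdot Y\subseteq4(X\cdot X)$ are covered by $K^3$ and $K^7$ translates of $X$, respectively. So $Y$ is a $(K^7+K^3)$-approximate subring. It is $\max(N,K)$-commensurable with $X$, and $|I|\le N|Y\cap I|$.

Let $Z_j$ be the set of elements of $I$ that are products of at most $c+1+j$ elements of $Y$. Let $G_j\le I$ be the additive group generated by $Z_j$. As $Z_0\supseteq Y\cap I$, we have $G_j=G_{j+1}$ for some $j\le\log_2N$. Then $G_j$ is an ideal of $\langle Y\rangle$, and the quotient is nilpotent of class at most $c$.

The set $Z_j$ is symmetric, contains $0$, and has density at least $1/N$ in $G_j$. Every element of $G_j$ is thus a sum of at most $3N$ elements of $Z_j$. Otherwise a geodesic of length $3N$ would give $N+1$ disjoint translates of $Z_j$. Hence $G_j\subseteq Y_{N_3}$ with $N_3=O(\log2N+\log(c+2))$.

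For (a), use Theorem \ref{thm:main} with $t=\lceil(\log\log16K)^{C+1}\rceil$. For (b), take $t=\lceil2K\Delta\rceil$ and note that
\[
\log_2K+\frac1{2K}<\log_2(K+1)\le\lfloor\log_2K\rfloor+1.
\]
For (c), use Theorem \ref{thm:char} with $I=S$ and $c=0$.
\end{proof}

\begin{example}\label{ex:N2}
For $K\ge2$, the set $\{-K,\dots,K\}\subseteq\Z$ is a $K$-approximate subring. The only subring of $\Z$ that is nilpotent modulo a finite ideal is $0$. So $N_2\ge2K+1$.
\end{example}

\begin{example}\label{ex:N4}
Let $c=\lfloor\log_2K\rfloor\ge1$, let $w\ge c$ be an integer, and let $R=x\Z[x]/(x^{c+1})$. The set
\[
X=\Bigl\{\sum_{i=1}^ca_ix^i:|a_i|\le w^{i^2}\Bigr\}
\]
satisfies $X\cdot X\subseteq X\subseteq X+X$, and $2^c$ translates of $X$ cover $X+X$. So $X$ is a $K$-approximate subring. If at most $w$ cosets of a subring $S$ cover $X$, then $jx\in S$ for some $j\ne0$. Now $(jx)^c\ne0$, and $R$ has no nonzero finite subgroup. As $w$ is arbitrary, $N_4\ge\lfloor\log_2K\rfloor$, whatever the other constants are.
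\end{example}

\section{Applications of the structural results}

\subsection{Sum--product phenomenon}

\begin{proof}[Proof of Theorem \ref{thm:sp}]
Suppose that $|X+X+X\cdot X|\le K_0|X|$, where $K_0$ is an integer. Then $|X-X|\le K_0^2|X|$ by the Pl\"unnecke--Ruzsa inequality. By \cite[Remark 2.2]{KM}, the set $X-X$ is a $(K_0^5+K_0^{19})$-approximate subring.

Apply Theorem \ref{thm:main} to $X-X$ with $t=1$, and put $N=e^\Delta$. Then $N$ cosets of $S$ cover a translate of $X$, so $|(X-X)\cap S|\ge|X|/N$. Also $|I|\le NK_0^2|X|$. If $K_0=\lceil|X|^{(\log\log|X|)^{-C}}\rceil$ with $C$ large enough, then $NK_0^2=|X|^{o(1)}$, as required.

In characteristic $m$, use Theorem \ref{thm:char} instead, with $K_0=\lceil|X|^{\epsilon/(Cm^3)}\rceil$. Then $N=(2K_0)^{O(m^3)}$, and $NK_0^2\le|X|^\epsilon$ when $C$ and $|X|$ are large.
\end{proof}

\subsection{Rings of polynomial growth}
The following argument needs only the qualitative content of Theorem \ref{thm:main}. The ingredient added to \cite{KM} is Lewin's theorem \cite{Lew} that a subring of finite index in a finitely generated ring is finitely generated.

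\begin{proof}[Proof of Theorem \ref{thm:gromov}]
For some $K$, the ring is an increasing union of finite $K$-approximate subrings $X^{(i)}$. This is shown at the start of the proof of \cite[Theorem 6.8]{KM}, without using torsion-freeness. Theorem \ref{thm:main} gives subrings $S_i$ with finite ideals $I_i$ such that $S_i/I_i$ is nilpotent and $N$ cosets of $S_i$ cover $X^{(i)}$, where $N$ does not depend on $i$.

Fix a non-principal ultrafilter, and let $S$ be the subring of elements that lie in $S_i$ for almost all $i$. Among any $N+1$ elements of the ring, some two are congruent modulo $S_i$ for almost all $i$. So $S$ has index at most $N$. By Lewin's theorem $S$ is finitely generated, and hence $S\subseteq S_i$ for some $i$.

Thus $I=S\cap I_i$ is a finite ideal of $S$, and $S/I$ is nilpotent, of class $c$ say. The subring $\{x\in S:xI=0\}$ has finite index, and it is nilpotent of class at most $c+1$.
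\end{proof}

\end{document}
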